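\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sign}{sign}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Av}{\mathsf{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\DOT}{\mathsf{DOT}}
\newcommand{\OR}{\mathsf{OR}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}

\title{Superpolynomial Lower Bounds for Adaptive Tolerant\\ Junta Testing with a Constant Gap}
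\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an adaptive algorithm needs $k^{\Omega(R(k)\log(1/(\eps_2-\eps_1)))}$ queries to decide
whether a Boolean function is $\eps_1$-close to or $\eps_2$-far from $k$-juntas, where
$R(k)=2^{\sqrt{\log\log k}/31}$. The bound applies once the gap $\eps_2-\eps_1$ is below an absolute
constant. It multiplies the exponent of Chen and Patel [FOCS 2023] by the unbounded factor $R(k)$, and
it is the first superpolynomial adaptive lower bound for a \emph{constant} gap. The main ingredient is
an Arthur--Merlin communication protocol of cost $m/2^{\Omega(\sqrt{\log m})}$ for the inner product
function on $m$ bits, built from a tower of totally real number fields.
\end{abstract}

\section{Introduction}

\noindent\textbf{Junta Testing.}
A function $f:\{\pm1\}^n\to\{\pm1\}$ is a \emph{$k$-junta} if its value is determined by some $k$ of
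its variables. The distance between two functions is the fraction of inputs on which they differ. In
the testing problem of Fischer et al.~\cite{FKRSS04}, an algorithm queries $f$ and must accept
$k$-juntas and reject functions that are $\eps$-far from all of them. For constant $\eps$, the adaptive
query complexity of this problem is $\Theta(k\log k)$ \cite{Bla09,CG04,Sag18}.\medskip

\noindent\textbf{Tolerant Testing.}
Parnas, Ron and Rubinfeld \cite{PRR06} asked for testers that also accept slightly corrupted inputs. A
\emph{$(k,\eps_1,\eps_2)$-tester} accepts functions within distance $\eps_1$ of a $k$-junta and rejects
functions at distance at least $\eps_2$ from every $k$-junta, each with probability at least $2/3$. We
call $\eps_2-\eps_1$ the \emph{gap}. The most basic question about this problem is whether
$\mathrm{poly}(k)$ queries suffice whenever $\eps_1<\eps_2$ are fixed constants.\medskip

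\noindent\textbf{Previous Results on Tolerant Junta Testing.}
For non-adaptive testers the answer is no: at a small constant gap the query complexity is
$2^{\tilde\Theta(\sqrt k)}$ \cite{CDLNS24,NP24}. Adaptive testers can do better. Following
\cite{DMN19,ITW21}, Chen, Patel and Servedio \cite{CPS26} gave one with $2^{\tilde O(k^{1/3})}$ queries,
by way of a connection with agnostic learning of conjunctions.

The strongest adaptive lower bound is that of Chen and Patel \cite{CP23}. They showed that
$k^{\Omega(\log(1/(\eps_2-\eps_1)))}$ queries are needed when $0.01\le\eps_1<\eps_2\le0.49$ and the gap
is at least $2^{-O(k^{0.99})}$. Tal and Yuan \cite{TY26} recently obtained a bound of the same form in a
regime where $\eps_1$ and $\eps_2$ tend to $1/2$. Both bounds are polynomial in $k$ when the gap is a
constant, so they leave the question above open.\medskip

\noindent\textbf{Our Contribution.}
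We answer the question in the negative. Throughout the paper, logarithms are to base $2$ and
\[R(k):=2^{\sqrt{\log\log k}/31}.\]

\begin{theorem}\label{thm:main}
There is an absolute constant $\eps_0>0$ such that the following holds for all large $k$. If
$0.01\le\eps_1<\eps_2\le0.49$ and $2^{-k^{0.99}}\le\eps_2-\eps_1\le\eps_0$, then every adaptive
$(k,\eps_1,\eps_2)$-tester makes
\[k^{\Omega\left(R(k)\,\log\frac1{\eps_2-\eps_1}\right)}\]
queries, even for functions of at most $6k$ variables.
\end{theorem}

The function $R(k)$ eventually exceeds every power of $\log\log k$. Hence there are fixed constants
$\eps_1<\eps_2$ for which no tester makes $\mathrm{poly}(k)$ queries. For smaller gaps the theorem gains
a factor $R(k)$ in the exponent over \cite{CP23}. It does not reach $2^{k^{\Omega(1)}}$, and it says
nothing about gaps larger than $\eps_0$; Section~\ref{sec:barriers} discusses both limitations.

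The gain comes from an \emph{upper} bound in communication complexity. In an Arthur--Merlin protocol
\cite{BFS86,GPW16}, a prover sees both inputs and the public coins, and then sends one message that each
player checks separately. Aaronson and Wigderson \cite{AW09} gave a protocol of cost $\tilde O(\sqrt m)$
for inner product, but its soundness requires the prover to speak \emph{before} the coins are tossed.
We know of no earlier protocol of cost $o(m)$ in the Arthur--Merlin order.

\begin{theorem}\label{thm:am}
For all large $m$, the inner product function on $\F_2^m\times\F_2^m$ has an Arthur--Merlin protocol
with error $o(1)$ and cost at most $m/2^{\sqrt{\log m}/30}$.
\end{theorem}

Theorem~\ref{thm:am} lets us approximate parities of $R(k)\log k$ bits by disjunctions of $k^{0.001}$
features. These parities are pairwise orthogonal and there are $k^{R(k)}$ of them, so they are hard for
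statistical queries \cite{BFJKMR94}. In the spirit of the connection in \cite{CPS26}, we plant one of them
in the Fourier spectrum of a random function. A PCP of proximity then forces every nearly optimal junta
to encode a legitimate disjunction. The factor $\log(1/(\eps_2-\eps_1))$ comes from limited
independence, as in \cite{CP23}; like \cite{TY26}, we use an error-correcting code for this step.\medskip

\noindent\textbf{Notation.}
For a real function $F$ on $\{\pm1\}^n$ and a set $J$ of variables, $\Av_JF$ is the function obtained
by averaging over the variables in $J$. Norms of functions are taken under the uniform distribution, and
$\|\Av_JF\|_1$ can only decrease when $J$ grows. We write
\[\cor_k(F):=\max_{|J|\ge n-k}\|\Av_JF\|_1 .\]
A Boolean function $f$ is at distance exactly $(1-\cor_k(f))/2$ from the class of $k$-juntas. For
vectors, $\ip xy$ and $\|x\|_1$ are the usual unnormalized quantities, and $x\cdot y$ is the inner
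product over $\F_2$.

\section{Lower Bounds for Tolerant Junta Testing}\label{sec:lb}

We prove a more general statement, in which $\eps_1$ and $\eps_2$ may approach $0$ or $1/2$.

\begin{theorem}\label{thm:general}
There is an absolute constant $\gamma_0>0$ such that the following holds for all large $k$. Let
$0<\eps_1<\eps_2<1/2$ satisfy $\eps_2-\eps_1\ge2^{-k^{0.99}}$ and
\[\gamma:=\frac{\eps_2-\eps_1}{\eps_2(1-2\eps_1)}\le\gamma_0.\]
Then every adaptive $(k,\eps_1,\eps_2)$-tester for functions of at most $6k$ variables makes
$k^{\Omega(R(k)\log(1/\gamma))}$ queries.
\end{theorem}

In the range of Theorem~\ref{thm:main} we have $\gamma\le5000(\eps_2-\eps_1)$, so that theorem follows.
The proof uses Theorem~\ref{thm:am} only through the next lemma, which is derived at the end of the
section.

\begin{lemma}\label{lem:cover}
Let $k$ be large, $m=\lceil R(k)\log k\rceil$, and let $U$ be a set of size $\lfloor k^{0.001}\rfloor$.
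There are a set $Y\subseteq\F_2^m\setminus\{0\}$ with $|Y|\ge2^{m-2}$ and subsets $S_x,S'_y\subseteq U$,
for $x\in\F_2^m$ and $y\in Y$, such that for every $y\in Y$,
\[\Pr_{x}\big[\,S_x\cap S'_y=\emptyset\iff x\cdot y=0\,\big]\ge0.99 .\]
\end{lemma}

The construction has three parameters, fixed in the proof of Theorem~\ref{thm:general}: integers $L$ and
$r$ with $L_0\le L\le k^{0.99}$ and $1\le r\le k^{0.99}+1$, and a real $\beta\in(0,1]$. Here $L_0$ is a
large absolute constant. The case $L=L_0$ already gives the result for a constant gap.

Let $M=10^4|U|$. By Hoeffding's inequality and a union bound, we can fix $x^1,\dots,x^M\in\F_2^m$ so that
\begin{equation}\label{eq:sample}
\Big|\Pr_{t\in[M]}[S_{x^t}\cap U'\ne\emptyset]-\Pr_x[S_x\cap U'\neq\emptyset]\Big|\le0.01
\qquad\text{for all }U'\subseteq U .
\end{equation}
The elements of $V:=[L]\times[M]\times U$ are called \emph{items}. A set $P\subseteq V$ is a
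\emph{selection} if every $(l,t,i)\in P$ has $i\in S_{x^t}$ and if, for each $l$, it has exactly $0.48M$
items with first coordinate $l$, all with different second coordinates. Every selection has size
$s:=0.48LM$.

For $\bx=(x_1,\dots,x_L)\in(\F_2^m)^L$ let $S(\bx):=\{(l,t,i)\in V: i\in S_{x_l}\}$. For a distribution
$\mu$ on such tuples and a set $I\subseteq V$, let
\[W_\mu(I):=\Pr_{\bx\sim\mu}[S(\bx)\cap I=\emptyset].\]
By the Gilbert--Varshamov bound there is a linear code $\calC\subseteq\F_2^L$ of dimension at least $L/2$
and distance at least $L/10$. Let $\mu_0$ be uniform on $(\F_2^m)^L$. For $\by\in Y^L$, let $\mu_\by$ be
uniform on the tuples with $(x_1\cdot y_1,\dots,x_L\cdot y_L)\in\calC^\perp$.

\begin{lemma}\label{lem:avoid}
(a) For every $\by\in Y^L$, some selection $P$ has $W_{\mu_\by}(P)\ge0.69^L$.
(b) If $|P\setminus I|\le0.01LM$ for some selection $P$, then $W_{\mu_0}(I)\le0.54^L$.
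\end{lemma}

\begin{proof}
(a) Each $S'_{y_l}$ meets $S_x$ for at least a $0.49$ fraction of all $x$. By \eqref{eq:sample} it meets
$S_{x^t}$ for at least $0.48M$ indices $t$. So there is a selection $P$ all of whose items $(l,t,i)$ have
$i\in S'_{y_l}$. Under $\mu_\by$, the vector $(x_l\cdot y_l)_l$ is uniform on $\calC^\perp$, so it is
zero with probability at least $2^{-L/2}$. Given that it is zero, the $x_l$ are independent, and each
$S_{x_l}$ misses $S'_{y_l}$ with probability at least $0.98$. Finally, $0.98/\sqrt2>0.69$.

(b) Suppose that $\eta_lM$ items of $P\setminus I$ have first coordinate $l$. The set
$\{i:(l,t,i)\in I\text{ for some }t\}$ meets $S_{x^t}$ for at least $(0.48-\eta_l)M$ indices $t$. By
\eqref{eq:sample} it misses a random $S_x$ with probability at most $0.53+\eta_l$. Hence
$W_{\mu_0}(I)\le\prod_l(0.53+\eta_l)\le0.54^L$ by the AM--GM inequality.
\end{proof}

The variables that a junta ignores will play the role of $I$. Part (b) does not apply to arbitrary sets,
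so we need a way to make a junta ignore something close to a selection. In the next lemma, each item is
represented by its own block of variables, and the blocks are disjoint. For a set $J$ of variables,
$\bar J\subseteq V$ is the set of items whose blocks meet $J$. For $I\subseteq V$, $\chi_I$ is the
product of all variables in the blocks of $I$. Thus $\Av_J\chi_I$ equals $\chi_I$ if
$I\cap\bar J=\emptyset$, and is zero otherwise.

\begin{lemma}\label{lem:enforce}
There is an absolute constant $\kappa>0$ for which the following exist: a set $\calV$ of at most
$k^{0.997}$ variables containing the blocks, an integer $j_0\le|\calV|$, a number $\theta\in[0,1]$, and a
distribution $\calE$ over functions $\{\pm1\}^\calV\to[-1,1]$, such that
$\Phi(J):=\E_{E\sim\calE}\|\Av_JE\|_1$ has these properties.
\begin{enumerate}[label=(\alph*)]
\item For every selection $P$ there is $J\subseteq\calV$ with $|J|=j_0$, $\bar J=P$ and $\Phi(J)=\theta$.
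\item If $|J|\ge j_0$ then $\Phi(J)\le\theta$. If moreover $\Phi(J)>\theta-\kappa$, then
$|P\setminus\bar J|\le0.01LM$ for some selection $P$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:A}. We can now describe the hard functions. Let
$A:=k-r-(|\calV|-j_0)$, so that $A\ge k/2$. An input is a tuple $(w,a,v,z)$ with $w\in\{\pm1\}^r$, an
\emph{address} $a\in\{\pm1\}^A$, a point $v\in\{\pm1\}^\calV$, and $z\in\{\pm1\}^{4k}$. The number of
variables is $5k+j_0\le6k$. Let $\chi(a)$ be the product of the bits of $a$, and let
$\psi(t):=\E[\sign(t+g)]$ for a standard Gaussian $g$. Given $\mu$, we draw $f$ as follows.
\begin{enumerate}
\item Independently for each address $a$, draw a function $F_a:\{\pm1\}^\calV\to[-1,1]$. With probability
$1/2$, draw it from $\calE$. Otherwise call $a$ \emph{Gaussian}, draw independent standard Gaussians
$g_{a,\bx}$, and set
\[Z_a(v):=\sum_\bx\sqrt{\mu(\bx)}\,g_{a,\bx}\,\chi_{S(\bx)}(v),\qquad F_a(v):=\psi\big(2^{-L}Z_a(v)\big).\]
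\item Set $F(w,a,v):=\beta\chi(a)F_a(v)$ if $w=1^r$, and $F(w,a,v):=\beta\chi(a)$ otherwise.
\item Independently for each input, let $f(w,a,v,z)$ be a random sign with mean $F(w,a,v)$.
\end{enumerate}
The two distributions are:
\begin{itemize}
\item[] $\calD_{NO}$: run this procedure with $\mu=\mu_0$.
\item[] $\calD_{YES}$: choose $\by\in Y^L$ uniformly and run it with $\mu=\mu_\by$.
\end{itemize}

\begin{lemma}\label{lem:query}
An adaptive algorithm that makes at most $T:=\lfloor2^{mL/84}\rfloor$ queries distinguishes $\calD_{YES}$
from $\calD_{NO}$ with advantage $o(1)$.
\end{lemma}

\begin{proof}
We may assume that no query is repeated. Reveal which addresses are Gaussian, and reveal $F_a$ for all
the others. This information has the same law in both cases. A query with $w=1^r$ and a Gaussian address
can be simulated from the \emph{observation} $2^{-L}Z_a(v)+g$, with $g$ a fresh standard Gaussian: take
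its sign, and multiply by $\chi(a)$ and by an independent sign of mean $\beta$. After fixing the remaining
randomness, we have a deterministic algorithm that adaptively picks $T$ pairs $(a_i,v_i)$ and receives
observations $h=(h_1,\dots,h_T)$.

Put $K_\mu(v):=\E_{\bx\sim\mu}[\chi_{S(\bx)}(v)]$. The vector $h$ determines the pairs, and so it
determines the matrix
\[\Sigma_\mu:=\mathrm{Id}+4^{-L}\big(\mathbb I_{a_i=a_j}\,K_\mu(v_iv_j)\big)_{i,j\le T}\ \succeq\ \mathrm{Id},\]
where $v_iv_j$ is the coordinatewise product. The conditional law of $h_i$ given the earlier observations
is the same as if the pairs had been fixed in advance. Therefore the density of $h$ under $\mu$ is the
$N(0,\Sigma_\mu)$ density evaluated at $h$. Also, under $\mu_0$ the standardized conditional observations
are independent standard Gaussians, and the sum of their squares is $h^\top\Sigma_{\mu_0}^{-1}h$.

Fix $v$ and let $\phi(\bx):=\chi_{S(\bx)}(v)\in\{\pm1\}$. The density of $\mu_\by$ with respect to
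$\mu_0$ is $\sum_{c\in\calC}(-1)^{\sum_lc_l\,x_l\cdot y_l}$. Hence
\[K_{\mu_\by}(v)-K_{\mu_0}(v)=\sum_{c\in\calC\setminus\{0\}}\widehat\phi(c_1y_1,\dots,c_Ly_L).\]
For a nonzero codeword $c$, the argument of $\widehat\phi$ takes each value with probability at most
$|Y|^{-L/10}$. Parseval's identity and Cauchy--Schwarz now give
\[\E_\by\big|K_{\mu_\by}(v)-K_{\mu_0}(v)\big|\le2^L\cdot2^{-(m-2)L/20}\le2^{-mL/21}\le T^{-4}.\]

Draw $h$ under $\mu_0$, and draw $\by$ independently. The operator norm of
$\Sigma_{\mu_\by}-\Sigma_{\mu_0}$ has expectation at most $T^{-2}$. So with probability $1-o(1)$ it is at
most $\eta:=T^{-3/2}$, and also $h^\top\Sigma_{\mu_0}^{-1}h\le2T$. In that event
$(1-\eta)\Sigma_{\mu_0}\preceq\Sigma_{\mu_\by}\preceq(1+\eta)\Sigma_{\mu_0}$. The ratio $\rho_\by(h)$ of
the densities under $\mu_\by$ and $\mu_0$ is then at least
\[(1+\eta)^{-T/2}\exp\big(-\eta T/(1-\eta)\big)=1-o(1).\]
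The total variation distance is $\E_h(1-\E_\by\rho_\by(h))_+\le\E_{h,\by}(1-\rho_\by(h))_+=o(1)$.
\end{proof}

It remains to compute the distances to $k$-juntas. Write $\theta_*:=(\theta+0.4^L)/2$ and
$\tau_*:=\beta(1-2^{-r}+2^{-r}\theta_*)$.

\begin{lemma}\label{lem:distance}
With probability $1-o(1)$,
\begin{align*}
f\sim\calD_{NO}\ \text{ has }\ &\cor_k(f)\le\tau_*-\beta2^{-r}4^{-L}+2^{1-k/8},\\
f\sim\calD_{YES}\ \text{ has }\ &\cor_k(f)\ge\tau_*+\beta2^{-r}4^{-L}-2^{1-k/8}.
\end{align*}
\end{lemma}

\begin{proof}
A subcube of codimension at most $k$ contains at least $2^{3k}$ inputs, and there are at most $3^{6k}$
subcubes. By Hoeffding's inequality, with probability $1-o(1)$ the averages of $f$ and $F$ differ by at
most $2^{-k}$ on all of them. In that case $|\cor_k(f)-\cor_k(F)|\le2^{-k}$. We claim next that
\begin{equation}\label{eq:cor}
\cor_k(F)=\beta(1-2^{-r}+2^{-r}\Lambda),\qquad\text{where }\
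\Lambda:=\max_{J\subseteq\calV,\ |J|\ge j_0}\ 2^{-A}\sum_a\|\Av_JF_a\|_1 .
\end{equation}
Indeed, $F$ has $k+j_0$ variables, so we maximize $\|\Av_JF\|_1$ over $|J|\ge j_0$. The sets
$J\subseteq\calV$ give the stated value. If $J$ contains an address bit, then $\Av_JF$ is an average of a
function that vanishes for $w\ne1^r$, so $\|\Av_JF\|_1\le\beta2^{-r}\le\beta(1-2^{-r})$. If $J$ contains
a bit of $w$ but no address bit, then $\chi(a)\Av_JF\ge0$ everywhere. So
$\|\Av_JF\|_1=\E[\chi(a)F]$, which is at most the value given by $J=\calV$. This proves \eqref{eq:cor}.

The $2^A\ge2^{k/2}$ functions $F_a$ are independent given $\mu$. With probability $1-o(1)$, the average
in \eqref{eq:cor} is therefore within $2^{-k/8}$ of its expectation for every $J$. That expectation is
\[\tfrac12\big(\Phi(J)+\Gamma_\mu(J)\big),\qquad\text{where }\
\Gamma_\mu(J):=\E\|\Av_J\psi(2^{-L}Z_a)\|_1\le2^{-L}.\]
We have $|\psi(t)-\sqrt{2/\pi}\,t|\le|t|^3/6$. For each $v$, the variable $Z_a(v)$ is a standard
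Gaussian, and $\Av_JZ_a(v)$ is a centered Gaussian of variance $W_\mu(\bar J)$. Thus
\[\Big|\Gamma_\mu(J)-\tfrac2\pi2^{-L}\sqrt{W_\mu(\bar J)}\Big|\le8^{-L}.\]

Let $\mu=\mu_0$ and $|J|\ge j_0$. If $\Phi(J)\le\theta-\kappa$, then
$\Phi(J)+\Gamma_\mu(J)\le\theta$, because $2^{-L}\le\kappa$. Otherwise Lemmas~\ref{lem:enforce}(b)
and~\ref{lem:avoid}(b) give $\Phi(J)+\Gamma_\mu(J)\le\theta+\frac2\pi0.37^L+8^{-L}$. For $L\ge L_0$, the
expectation is at most $\theta_*-4^{-L}$ in both cases.

Let $\mu=\mu_\by$. Lemmas~\ref{lem:avoid}(a) and~\ref{lem:enforce}(a) give a set $J$ of size $j_0$ with
$\Phi(J)+\Gamma_\mu(J)\ge\theta+\frac2\pi0.415^L-8^{-L}$. For $L\ge L_0$, its expectation is at least
$\theta_*+4^{-L}$. Substituting both bounds in \eqref{eq:cor} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $L:=\lfloor\frac12\log(1/(8\gamma))\rfloor$. Then $L\ge L_0$ if $\gamma_0$ is small enough, and
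$L\le k^{0.99}$ because $\gamma\ge\eps_2-\eps_1$. Choose $r$ with $2^{-r}\le\eps_2<2^{1-r}$, and choose
$\beta$ so that $\tau_*=1-\eps_1-\eps_2$. Since $1-\eps_2\le1-2^{-r}+2^{-r}\theta_*\le1$, we get
$1\ge\beta\ge1-\eps_1-\eps_2\ge(1-2\eps_1)/2$. It follows that
\[\beta2^{-r}4^{-L}\ \ge\ \frac{1-2\eps_1}2\cdot\frac{\eps_2}2\cdot8\gamma\ =\ 2(\eps_2-\eps_1).\]
Moreover $2^{1-k/8}<\eps_2-\eps_1$. By Lemma~\ref{lem:distance}, with probability $1-o(1)$ a function from
$\calD_{NO}$ has $\cor_k<1-2\eps_2$, and a function from $\calD_{YES}$ has $\cor_k>1-2\eps_1$. A tester
therefore distinguishes the two distributions with advantage $1/3-o(1)$. By Lemma~\ref{lem:query} it makes
more than $\lfloor2^{mL/84}\rfloor=k^{\Omega(R(k)\log(1/\gamma))}$ queries.
\end{proof}

To derive Lemma~\ref{lem:cover} we need the formal definition of a protocol. An \emph{Arthur--Merlin
protocol} of cost $c$ specifies, for each outcome of some public coins, a list of at most $2^c$
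\emph{certificates}. A certificate consists of an output value and a combinatorial rectangle, and it is
\emph{accepted} if the input $(x,y)$ lies in the rectangle. The protocol has error $\delta$ if, for every
input, with probability at least $1-\delta$ some certificate is accepted and all accepted certificates
have the correct output.

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
For our choice of $m$, the cost in Theorem~\ref{thm:am} is $o(\log k)$. Fix the coins so that the protocol
is correct on a $0.995$ fraction of all pairs, and identify the certificates of output $1$ with distinct
elements of $U$. Let $S_x$ contain those whose rectangle has row $x$, and let $S'_y$ contain those whose
rectangle has column $y$. On a correct pair, the two sets intersect exactly when $x\cdot y=1$. By Markov's
inequality, at least half of all $y$ are correct for $99\%$ of all $x$. Let $Y$ consist of the nonzero
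such $y$.
\end{proof}

\section{An Arthur--Merlin Protocol for Inner Product}\label{sec:am}

We first describe the idea. The inputs are cut into $16$ segments, and Merlin claims the inner products
on $N_j$ pieces of the $j$-th segment. From this claim Alice forms a vector $\xi_j$, chosen so that a
false claim mispredicts the single number $\ip{\xi_j}{y_j}$ by at least $N_j$. Here $y_j$ is Bob's
segment. Sampling could detect such an error. But $\xi_j$ depends on the claim, and a test that withstands
a union bound over all claims is too expensive.

Instead we recurse on the \emph{sum} $\xi=\sum_j\xi_j$, which is only as long as one segment. Once
$\ip\xi{y_j}$ is known, the error reappears in the prediction of $\ip{\xi-\xi_j}{y_j}$. We take
$N_1\ll\dots\ll N_{16}$. For the last false claim $j$, the vector $\xi-\xi_j$ then depends only on much
shorter claims, and sampling becomes cheap.

The ingredients have the following origins. The sampling test is a version of the Goldwasser--Sipser set
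lower bound protocol \cite{GS86}, which was applied to gap inner products in \cite{CW19}. Checking many
values at once through a sum of squares is the convexity trick of Behrend \cite{Beh46} and of Alon, Moitra
and Sudakov \cite{AMS12}; it also underlies the rational proofs of \cite{AM12}. Relying on a statistic
known in advance goes back to Feigenbaum and Fortnow \cite{FF93}. Rings of integers were used as
error-correcting codes by Lenstra \cite{Len86}, and towers like ours appear in recent combinatorial
constructions such as \cite{Poh26}.

\begin{fact}[Golod--Shafarevich \cite{GoS64}; see \cite{Roq67}]\label{fact:gs}
A real quadratic field with at least eight ramified primes has an infinite pro-$2$ extension that is
unramified at all finite and infinite places.
\end{fact}

Apply this to $\mathbb Q(\sqrt{d_0})$, where $d_0$ is a product of eight distinct primes that are $1$
modulo $4$, and put $\Delta:=\sqrt{d_0}$. An infinite pro-$2$ group has an infinite chain of open
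subgroups, each of index $2$ in the previous one. So we obtain totally real fields
$K_2\subset K_4\subset K_8\subset\cdots$, where $K_N$ has degree $N$ and odd discriminant $\Delta^N$.

We identify an element of $K_N$ with the vector in $\R^N$ of its real embeddings. Multiplication is then
coordinatewise, the ring of integers $\calO_N$ is a lattice, and $\ip\alpha{\alpha'}=\Tr(\alpha\alpha')$.
The next two lemmas are proved in Appendix~\ref{app:B}.

\begin{lemma}\label{lem:lattice}
(i) Every nonzero $\alpha\in\calO_N$ has $\|\alpha\|_1\ge N$.
(ii) For an integer $X\ge1$, at most $(2X+1)^N$ elements of $\calO_N$ have $\|\alpha\|_\infty\le X$.
(iii) Every point of $\R^N$ is within $\ell_\infty$-distance $6\Delta$ of $\calO_N$.
\end{lemma}

In this section $n$ is a large upper bound on the lengths of all vectors held by the players, $B$ is a
power of two with $\log^2n\le B\le n$, and $\ell\ge B$ is a power of two. A \emph{test} of cost $c$
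specifies, for each outcome of the coins and each claim $z$, a list of at most $2^c$ rectangles. The claim
\emph{passes} if the input lies in one of them. Costs add when tests and protocols are combined, because
an intersection of rectangles is a rectangle. A message from one player to the other can be included in a
certificate, where the sender checks it.

\begin{lemma}[Sampling test]\label{lem:coarse}
Let Alice hold $x\in[-X,X]^d$ and Bob hold $y\in[-B,B]^d$, with $d\le n$. There is a test of cost
$O(d/B+\log n)$ for claims about $\ip xy$ such that the true value passes with probability at least
$1-2e^{-n}$, and, for every $t\ge0$,
\[\Pr\big[\text{some $z$ with $|z-\ip xy|\ge t$ passes}\big]\le4n\exp\big(-t/(3XB^2)\big).\]
\end{lemma}

The next lemma turns any false claim about many inner products into a large error in one linear
combination of them.

\begin{lemma}\label{lem:challenge}
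Let $N\ge B^{24}\ell$ and $Nd\le n$. Suppose that each of the $16N$ coordinates of $g\in\calO_N^{16}$ is
the inner product of two vectors in $[-B,B]^d$, one held by each player. There is a test of cost
$O(Nd\log n/B+N\log n)$ for claims $z\in\calO_N^{16}$ about $g$, and a map
$z\mapsto u(z)\in\calO_N^{16}$ that depends only on the coins and has $\|u(z)\|_\infty\le B^6$, such that
with probability at least $1-2^{-2\ell}$:
\begin{center}
the claim $g$ passes, and every $z\neq g$ that passes has $\ip{u(z)}{z-g}\ge N$.
\end{center}
\end{lemma}

\begin{proof}
Put $D:=B^5$ and $W:=B^4$. The coins include independent offsets $r_\sigma$, uniform in $[0,D)$, one for
each coordinate $\sigma$. Let $v_\sigma(z)\in[-D/2,D/2)$ be the residue of $z_\sigma+r_\sigma$ modulo $D$.
Call $\sigma$ \emph{borderline} for $z$ if $|v_\sigma(z)|\ge D/2-W$. Let $u(z)$ be a point of
$\calO_N^{16}$ within $\ell_\infty$-distance $6\Delta$ of $Bv(z)$. The claim $z$ passes if:
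\begin{enumerate}
\item $\|v(z)\|_2^2\ge16ND^2/12-N/B$, and at most $64N/B$ coordinates are borderline.
\item For each borderline $\sigma$, Alice sends her vector rounded to multiples of $1/(2BdD)$, and its
inner product with Bob's vector is within $1/(2D)$ of $z_\sigma$. The true value satisfies this, and any
value that satisfies it has $|z_\sigma-g_\sigma|\le1/D$.
\item Each $z_\sigma$ passes the sampling test, with independent coins for different coordinates.
\end{enumerate}
The cost is as stated. Let $t_\sigma$ be the supremum of $|z_\sigma-g_\sigma|$ over the values that pass
the sampling test at $\sigma$, or $0$ if none does. We claim that with probability at least
$1-2^{-2\ell}$, the claim $g$ passes and
\begin{equation}\label{eq:good}
\|v(g)\|_2^2\le16ND^2/12+N/B,\qquad\sum_{\sigma:\,t_\sigma>W}t_\sigma\le W\ell .
\end{equation}
The $v_\sigma(g)$ are independent and uniform. By Hoeffding's inequality, $\|v(g)\|_2^2$ is within $N/B$
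of its mean $16ND^2/12$, except with probability $2\exp(-2N/B^{22})$. The number of borderline coordinates
of $g$ has mean $32N/B$, so it exceeds $64N/B$ with probability at most $e^{-N/B}$. The sampling tests
fail on $g$ with probability at most $32ne^{-n}$. Finally, for $t\ge W$ Lemma~\ref{lem:coarse} gives
$\Pr[t_\sigma>t]\le\exp(-t/(4B^3))$. Hence
\[\E\exp\big(t_\sigma\mathbb I_{t_\sigma>W}/(8B^3)\big)\le1+2e^{-B/8}.\]
The product of these expectations over all $\sigma$ is at most $2$. By independence, the second inequality
of \eqref{eq:good} fails with probability at most $2e^{-B\ell/8}$. The four failure probabilities add up
to less than $2^{-2\ell}$.

Assume \eqref{eq:good}, let $z\ne g$ pass, and put $e:=z-g$. Call $\sigma$ \emph{exceptional} if it is
borderline for $z$ or if $|e_\sigma|>W$. Then
\[\sum_{\sigma\text{ exceptional}}|e_\sigma|\le\frac{64N}{BD}+W\ell\le\frac{65N}{BD}.\]
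If $\sigma$ is not exceptional, then $v_\sigma(g)=v_\sigma(z)-e_\sigma$, and so
\[2v_\sigma(z)e_\sigma=e_\sigma^2+v_\sigma(z)^2-v_\sigma(g)^2.\]
For every $\sigma$, both $|2v_\sigma(z)e_\sigma|$ and $|v_\sigma(z)^2-v_\sigma(g)^2|$ are at most
$D|e_\sigma|$. Summing over all coordinates,
\[2\ip{v(z)}e\ \ge\sum_{\sigma\text{ not exceptional}}e_\sigma^2+\|v(z)\|_2^2-\|v(g)\|_2^2-\frac{130N}B
\ \ge\sum_{\sigma\text{ not exceptional}}e_\sigma^2-\frac{132N}B .\]
Lemma~\ref{lem:lattice}(i) gives $\|e\|_1\ge N$. So the non-exceptional coordinates carry at least half
of $\|e\|_1$, and by Cauchy--Schwarz their squares add up to at least
$\|e\|_1^2/(64N)\ge\|e\|_1/64$. It follows that $\ip{v(z)}e\ge\|e\|_1/200$. Therefore
$\ip{u(z)}e\ge(B/200-6\Delta)\|e\|_1\ge N$.
\end{proof}

\subsection{The Recursion}

Fix a power of two $H$ and write $\calO:=\calO_H$. In the problem $\DOT_G$, one player holds a list
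$x_1,\dots,x_{16}\in\calO^G$ and the other holds a single $y\in\calO^G$. These are real vectors of length
$HG\le n$, and they are promised to have $\ell_\infty$-norm at most $B$. The output is the list of the $16$
integers $\ip{x_a}y$. Let $\cost(G,\ell)$ be the least cost of a protocol for $\DOT_G$ with error
$2^{-\ell}$. It does not matter which player holds the list. By Lemma~\ref{lem:lattice}(ii), sending $y$
and the answers gives
\begin{equation}\label{eq:base}
\cost(1,\ell)=O(H\log B+\log n).
\end{equation}

\begin{lemma}\label{lem:step}
If $16$ divides $G$ and $B^{400}\ell\le H$, then
\[\cost(G,\ell)\le8\cost(G/16,B^{400}\ell)+O(HG\log n/B+H).\]
\end{lemma}

\begin{proof}
Let Alice hold the list. Cut each vector into $16$ segments $x_{j,a},y_j\in\calO^{G/16}$, $j\in[16]$. Put
$N_j:=B^{24j}\ell$ for $0\le j\le16$. For $j\ge1$, every embedding of $K_{N_j}$ extends to $H/N_j$
embeddings of $K_H$. This divides the real coordinates of segment $j$ into $N_j$ pieces of equal size. The
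inner products of $x_{j,a}$ and $y_j$ on these pieces are the coordinates of
\[g_{j,a}:=\Tr_{K_H/K_{N_j}}\Big(\sum_{i\le G/16}(x_{j,a})_i\,(y_j)_i\Big)\in\calO_{N_j}.\]
The vectors $g_j:=(g_{j,a})_{a\le16}$ determine the output. Multiplication by $u\in\calO_{N_j}$ maps
$\calO^{G/16}$ to itself and scales piece $\sigma$ by $u_\sigma$. Thus
$\ip{ux_{j,a}}{y_j}=\ip u{g_{j,a}}$.

A certificate has three parts, and all tests and subprotocols use independent coins.
\begin{enumerate}
\item For each $j$, it contains a claim $z_j\in\calO_{N_j}^{16}$ about $g_j$ with
$\|z_j\|_\infty\le B^2n$, which must pass the test of Lemma~\ref{lem:challenge}. The output is computed
from these claims. Let $u_j:=u(z_j)$. Alice can form
\[\xi_j:=\sum_au_{j,a}x_{j,a}\in\calO^{G/16},\qquad\xi:=\sum_j\xi_j .\]
These vectors satisfy $\ip{\xi_j}{y_j}=\ip{u_j}{g_j}$. The $\ell_\infty$-norms of $\xi$ and of $\xi-\xi_j$
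are at most $256B^7\le B^8$.

\item Alice writes $\xi=\sum_{i=0}^7b^i\xi^{(i)}$ with $b:=\lfloor B/(6\Delta)\rfloor$,
$\xi^{(i)}\in\calO^{G/16}$ and $\|\xi^{(i)}\|_\infty\le B$. To do so, she rounds $\xi/b$ to a lattice point
$\xi'$ by Lemma~\ref{lem:lattice}(iii), takes $\xi^{(0)}:=\xi-b\xi'$, and continues with $\xi'$. After
seven steps the remainder has norm at most $256(B/b)^7+12\Delta\le B$.

For each $i$, the certificate contains a certificate for $\DOT_{G/16}$ with error $2^{-B^{400}\ell}$, in
which Alice holds $\xi^{(i)}$ and Bob holds the list $y_1,\dots,y_{16}$. Together these give a claimed
value $s_j$ for each $\ip\xi{y_j}$.

\item For each $j$, the claim that $\ip{\xi-\xi_j}{y_j}$ equals $s_j-\ip{u_j}{z_j}$ must pass the sampling
test with $X=B^8$.
\end{enumerate}
By Lemma~\ref{lem:lattice}(ii), the tuple $(z_1,\dots,z_j)$ has at most $2^{BN_j}$ possible values. Since
$BN_{16}\le H$, the cost is as stated.

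Now fix an input. Except with probability $16\cdot2^{-2\ell}$, the conclusion of Lemma~\ref{lem:challenge}
holds for every $j$. Fix coins for part 1 for which it does. Each $\xi_j$ is now a function of $z_j$ alone.

A union bound over the at most $2^{B^{385}\ell}$ tuples of claims shows that, except with probability
$2^{-2\ell}$, all eight subprotocols of part 2 are correct for every tuple. In that case part 2 can always
be satisfied, and it forces $s_j=\ip\xi{y_j}$. The value claimed in part 3 is then
\begin{equation}\label{eq:swap}
s_j-\ip{u_j}{z_j}=\ip{\xi-\xi_j}{y_j}-\ip{u_j}{z_j-g_j}.
\end{equation}
In particular, the true claims extend to an accepted certificate, except with a further probability of
$32e^{-n}\le2^{-2\ell}$.

Suppose that an accepted certificate contains a false claim, and let $j$ be the largest index with
$z_j\neq g_j$. By \eqref{eq:swap} and Lemma~\ref{lem:challenge}, the $j$-th sampling test of part 3 has
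passed a value that is wrong by at least $N_j$. Alice's input to this test is
\[\xi-\xi_j=\sum_{i<j}\xi_i(z_i)+\sum_{i>j}\xi_i(g_i),\]
which is one of at most $2^{BN_{j-1}}$ vectors. These vectors do not depend on the coins of the test. By
Lemma~\ref{lem:coarse}, the probability that the test passes such a value for any of them is at most
\[2^{BN_{j-1}}\cdot4n\exp\big(-N_j/(3B^{10})\big)
=4n\cdot2^{BN_{j-1}}\exp\big(-B^{14}N_{j-1}/3\big)\le2^{-2\ell}.\]
Summing over $j$, the total error is at most $34\cdot2^{-2\ell}\le2^{-\ell}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:am}]
Let $t:=\lfloor\sqrt{\log m}/29\rfloor$, $B:=4^t$ and $G:=16^t$. Let $H$ be the least power of two with
$n:=HG\ge m$, and pad the inputs with zeros to length $n<2m$. For large $m$ we have $\log^2n\le B\le n$.
Also $\log H\ge841t^2-4t\ge\log B^{400t+1}$. So we may apply Lemma~\ref{lem:step} $t$ times, starting from
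$\ell=B$. With \eqref{eq:base} this gives
\[\cost(G,B)\le8^t\cdot O(H\log B)+\sum_{i<t}8^i\cdot O\big(H16^{t-i}\log n/B+H\big)=O(nt2^{-t}),\]
which is at most $m/2^{\sqrt{\log m}/30}$ for large $m$.

It remains to reduce inner product over $\F_2$ to $\DOT_G$. The discriminant of $K_H$ is odd, so the trace
form is nondegenerate on $\calO/2\calO\cong\F_2^H$. Alice reads each group of $H$ bits as an element of
$\calO/2\calO$ in a fixed basis, and Bob does the same in the dual basis. By Lemma~\ref{lem:lattice}(iii),
every class modulo $2\calO$ has a representative of $\ell_\infty$-norm at most $12\Delta\le B$. The
players obtain vectors in $\calO^G$ whose inner product modulo $2$ is the answer. Alice uses $16$ copies of
her vector as the list.
\end{proof}

\section{Barriers to Stronger Lower Bounds}\label{sec:barriers}

The statement one would most like is a $2^{k^{\Omega(1)}}$ lower bound for all constants
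$0<\eps_1<\eps_2<1/2$. Theorem~\ref{thm:main} falls short of it in two ways, and we have neither proved nor
refuted it. The remarks below explain where our argument stops. They are not impossibility results.

The first shortfall is the size of the bound. Section~\ref{sec:lb} turns Lemma~\ref{lem:cover}, for any
large value of $m$, into a lower bound of $2^{\Omega(m\log(1/\gamma))}$. So a protocol of cost $m^{1-c}$
would give $2^{(\log k)^{1+\Omega(1)}}$ at a constant gap. In our recursion, the sampling tests of the
first level already cost about $m/B$. Each level halves the instance but multiplies the number of pieces
by $B^{O(1)}$. There is thus room for $O(\log m/\log B)$ levels, and the two constraints balance at
$\log B=\Theta(\sqrt{\log m})$. An exponential lower bound by this route would need a protocol of
logarithmic cost. This should not be expected for inner product, which a recent preprint \cite{PP26}
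reports to be hard for the stronger model of randomized $\mathsf{PP}$ protocols.

The second shortfall is the size of the gap. The value of $\eps_0$ is limited by the constant $\kappa$ of
Lemma~\ref{lem:enforce}, and in our construction even the best junta errs on a constant fraction of the
part that enforces a selection. Whether $\mathrm{poly}(k)$ queries suffice for $\eps_1=0.01$ and
$\eps_2=0.49$, a case singled out in \cite{TY26}, remains open.

\appendix
\section{Missing Proofs from Section~\ref{sec:lb}}\label{app:A}

We use short PCPs of proximity in the following form. Circuits have fan-in two, and their size includes
the inputs.

\begin{fact}[\cite{BGHSV06}; see also \cite{Din07}]\label{fact:pcp}
There is a constant $q\ge2$ such that every Boolean circuit of size $S$ has a randomized non-adaptive
verifier with the following properties. It reads $q$ distinct bits from the input and from a proof of
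length $O(S^{1.001})$. Every satisfying input has a proof that is accepted with probability $1$. If an
input differs from every satisfying input in more than a $10^{-4}$ fraction of its bits, then every proof
is rejected with probability at least $1/2$.
\end{fact}

We also need a gadget for disjunctions. Let $\chi_1,\dots,\chi_j$ be parities on disjoint nonempty sets of
variables, and let
\[\OR(\chi_1,\dots,\chi_j):=\chi_1\cdot\mathbb I_{\chi_1=\dots=\chi_j}
=2^{1-j}\sum_{I\subseteq[j],\ |I|\text{ odd}}\ \prod_{i\in I}\chi_i .\]
This function has $L_1$-norm $2^{1-j}$. If $J$ avoids the variables of exactly $j'\ge1$ of the parities,
then $\Av_J$ maps it to $2^{j'-j}$ times the gadget on those $j'$ parities. Hence
\begin{equation}\label{eq:or}
\|\Av_J\OR(\chi_1,\dots,\chi_j)\|_1=
\begin{cases}2^{1-j}&\text{if $J$ avoids the variables of some $\chi_i$,}\\0&\text{otherwise.}\end{cases}
\end{equation}

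\begin{proof}[Proof of Lemma~\ref{lem:enforce}]
\emph{Probes.} Let $p:=10^4|V|$. We first choose nonempty sets $Q_1,\dots,Q_p\subseteq V$ of total size at
most $2p|U|$ with the following property.
\begin{itemize}
\item[($*$)] If $P$ is a selection and $|I\setminus P|\ge0.005LM$, then at least $0.001p$ of the $Q_j$
miss $P$ and meet $I$.
\end{itemize}
Put each item into each $Q_j$ independently with probability $1/(LM)$. For given $P$ and $I$, each $Q_j$
misses $P$ and meets $I$ with probability at least $0.52(1-e^{-0.005})>0.002$. By the Chernoff bound,
($*$) fails with probability at most $4^{|V|}e^{-p/4000}=o(1)$. Some $Q_j$ is empty with probability at
most $pe^{-|U|}=o(1)$. The size bound holds with probability at least $1/2$, so suitable sets exist.

Consider the circuit that takes bits $b_1,\dots,b_p$ and the indicator vector of a set $P\subseteq V$, and
accepts if $P$ is a selection and $b_j=\mathbb I_{Q_j\cap P=\emptyset}$ for all $j$. Its size is
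$O(p|U|)=O(k^{0.993})$. Apply Fact~\ref{fact:pcp}, and call the bits of the input and of the proof
\emph{control bits}. Their number $N$ satisfies $s\le N\le k^{0.995}$.

\smallskip\noindent\emph{Variables.} Define a distribution $\pi$ on control bits. With probability $1/2$
take a uniform bit among the $q$ read in a random run of the verifier, and otherwise take a uniform $b_j$.
Let $\Omega\in[2N,3N]$ be a multiple of $s$. Choose positive integers $\omega_c\ge N\pi(c)$ that add up to
$\Omega$, and put $\lambda(c):=\omega_c/\Omega$. Then $\lambda(c)\ge\pi(c)/3$.

Each control bit $c$ has two literals $(c,0)$ and $(c,1)$. Each of them gets its own block of $\omega_c$
variables, whose parity is denoted by $\chi_{c,0}$ or $\chi_{c,1}$. Each item gets a block of $\Omega/s$
variables. Let $\calV$ be the union of all blocks. Then $|\calV|=O(N|U|)\le k^{0.997}$. Set $j_0:=2\Omega$.

\smallskip\noindent\emph{The distribution $\calE$.} Choose one of the following four options uniformly.
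\begin{enumerate}
\item Draw $c\sim\lambda$ and output $\OR(\chi_{c,0},\chi_{c,1})$.
\item Put each item into a set $I$ independently with probability $1-e^{-1/s}$, and output $\chi_I/4$.
\item Draw $j\in[p]$ uniformly and output $\OR(\chi_{b_j,0},\chi_{Q_j})$.
\item Draw a run of the verifier, reading bits $c_1,\dots,c_q$, and draw a uniform $\alpha\in\{0,1\}^q$. If
the run rejects the values $\alpha$, output $\OR(\chi_{c_1,1-\alpha_1},\dots,\chi_{c_q,1-\alpha_q})$.
Otherwise output the constant $2^{1-q}$.
\end{enumerate}
Fix $J\subseteq\calV$, and call a literal \emph{kept} if $J$ avoids its block. Let $\lambda_0$ and
$\lambda_2$ be the $\lambda$-measures of the control bits with no kept literal and with two kept literals.
Write $|\bar J|=(1+\tau)s$. Let $\delta_3$ and $\delta_4$ be the probabilities that $\Av_J$ annihilates the
output of options 3 and 4. Put $\theta:=\frac14(1+\frac1{4e}+2^{1-q})$. By \eqref{eq:or},
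\begin{equation}\label{eq:loss}
4\big(\theta-\Phi(J)\big)=\frac{\lambda_0}2+\frac{e^{-1}-e^{-1-\tau}}4+\frac{\delta_3}2+2^{1-q}\delta_4 .
\end{equation}

\smallskip\noindent\emph{Part (a).} Assign the control bits according to $P$ and a proof that is always
accepted. Let $J$ be the union of the blocks of the false literals and of the items of $P$. Then
$|J|=2\Omega$, $\bar J=P$ and $\lambda_0=\tau=\delta_3=\delta_4=0$.

\smallskip\noindent\emph{Part (b).} The blocks that meet $J$ have total size
$\Omega(2+\lambda_0-\lambda_2+\tau)$. So $|J|\ge2\Omega$ implies $\lambda_2\le\lambda_0+\tau$, and in
particular $\tau\ge-\lambda_0$. If $\tau\le0$, the second term of \eqref{eq:loss} is at least
$\tau/4\ge-\lambda_0/4$. If $\tau\ge0$, it is at least $\min(\tau,1)/20$. In both cases the first two terms
add up to at least $\max(\lambda_0,\lambda_2)/20$. This proves $\Phi(J)\le\theta$. It also shows that if
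$\Phi(J)>\theta-\kappa$, then $\lambda_0,\lambda_2,\delta_3,\delta_4$ are all at most
$\eta:=2^{q+7}\kappa$. We take $\kappa$ small in terms of $q$.

Call a control bit \emph{regular} if exactly one of its literals is kept, and assign it the value of that
literal. Assign $0$ to the other bits. These irregular bits have $\pi$-measure at most $6\eta$. So the
verifier reads one of them with probability at most $12q\eta$, and at most $12\eta p$ of the $b_j$ are
irregular. Suppose that a run reads only regular bits and rejects. With probability $2^{-q}$ the pattern
$\alpha$ in option 4 equals the values read, and then the output is annihilated. Hence the verifier rejects
our assignment with probability at most $12q\eta+2^q\eta<1/2$.

By Fact~\ref{fact:pcp}, there is a selection $P$ such that the value assigned to $b_j$ equals
$\mathbb I_{Q_j\cap P=\emptyset}$ for all but $10^{-4}(p+|V|)\le2\cdot10^{-4}p$ indices $j$. Suppose that
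$Q_j$ misses $P$ and meets $\bar J$, and that $b_j$ is regular and has the correct value $1$. Then
$(b_j,0)$ is not kept, so the output of option 3 for this $j$ is annihilated. The number of $Q_j$ that miss
$P$ and meet $\bar J$ is therefore at most $(2\cdot10^{-4}+13\eta)p<0.001p$. By ($*$), we have
$|\bar J\setminus P|<0.005LM$. Finally,
\[|P\setminus\bar J|=|\bar J\setminus P|-\tau s\le0.005LM+\eta s\le0.01LM .\qedhere\]
\end{proof}

\section{Missing Proofs from Section~\ref{sec:am}}\label{app:B}

\begin{proof}[Proof of Lemma~\ref{lem:lattice}]
The norm $\prod_i\alpha_i$ of a nonzero $\alpha\in\calO_N$ is a nonzero integer. The AM--GM inequality
gives (i). It also follows that a half-open unit cube contains at most one point of $\calO_N$, which gives
(ii).

For (iii), the dual lattice $\calO_N^*$ is the inverse different, a fractional ideal of norm $\Delta^{-N}$.
So every nonzero $\zeta\in\calO_N^*$ has $\prod_i|\zeta_i|\ge\Delta^{-N}$. In particular, each half-open
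cube of side $1/\Delta$ contains at most one point of $\calO_N^*$, and therefore
\[\sum_{\zeta\in\calO_N^*}\prod_i\max(1,\Delta|\zeta_i|)^{-2}\le\Big(2+2\sum_{j\ge1}j^{-2}\Big)^N\le6^N.\]
Let $\phi$ be the density of a sum of four independent variables, each uniform on
$[-3\Delta/2,3\Delta/2]$. It is continuous and supported on $[-6\Delta,6\Delta]$. Its Fourier transform
satisfies $\widehat\phi(0)=1$ and $|\widehat\phi(t)|\le\max(1,3\Delta|t|)^{-4}$. For nonzero $\zeta$ this
gives
\[\prod_i|\widehat\phi(\zeta_i)|\le\prod_i(3\Delta|\zeta_i|)^{-2}\max(1,\Delta|\zeta_i|)^{-2}
\le9^{-N}\prod_i\max(1,\Delta|\zeta_i|)^{-2}.\]
The sum of the left side over all nonzero $\zeta$ is thus at most $(2/3)^N<1$. By Poisson summation,
$\sum_{\alpha\in\calO_N}\prod_i\phi(v_i-\alpha_i)>0$ for every $v\in\R^N$. Hence some $\alpha$ has
$\|v-\alpha\|_\infty\le6\Delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coarse}]
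Claims with $|z|>XBd$ never pass. For the other claims put $p(z):=\frac14+\frac z{8XBd}$, which lies in
$[\frac18,\frac38]$. Let $z_0:=\ip xy$ and $s:=\lceil d/B\rceil$.

A \emph{round} consists of a uniform coordinate $i$, a uniform sign $\sigma$, and two independent uniform
thresholds in $[0,1]$. Alice passes the round if the first threshold is below $(1+\sigma x_i/X)/2$. Bob
passes it if the second is below $(1+\sigma y_i/(2B))/2$. Both pass with probability $p(z_0)$. A
\emph{trial} consists of $s$ independent rounds, and the coins list $n8^s$ independent trials.

A \emph{lower certificate} for $z$ points to one of the first $\lceil np(z)^{-s}\rceil$ trials, and it is
accepted if both players pass all rounds of that trial. The value $z_0$ has an accepted lower certificate
except with probability $e^{-n}$. Now suppose that $z_0+t\le XBd$. Every claim $z\ge z_0+t$ must use one of
the first $\lceil np(z_0+t)^{-s}\rceil$ trials. So the probability that any such claim has an accepted
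lower certificate is at most
\[2n\Big(\frac{p(z_0)}{p(z_0+t)}\Big)^s\le2n\Big(1-\frac t{3XBd}\Big)^s\le2n\exp\big(-t/(3XB^2)\big).\]
The test asks for a lower certificate for $z$ on the input $(x,y)$, and for a lower certificate for $-z$ on
the input $(-x,y)$. Its cost is $2\log(n8^s)=O(d/B+\log n)$.
\end{proof}

\end{document}
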